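\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\git}{/\!\!/}
\newcommand{\Osc}{\Omega^{\mathrm{sc}}}
\newcommand{\ICst}{IC^{\mathrm{st}}}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
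\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title{\textbf{Characteristic cycles of moduli spaces and the Coulomb branch formula}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a formula for the characteristic cycle of the intersection complex on the good moduli space of a smooth stack with enough stable points. Each multiplicity is the value at infinity of the Poincar\'e series of the equivariant vanishing cohomology of an \'etale slice. For quivers, we identify these multiplicities with the single-centered invariants of Manschot--Pioline--Sen. This proves their conjectural Coulomb branch formula for every quiver with a general potential, and shows that the single-centered invariants are nonnegative integers. For moduli of semistable vector bundles on curves and of sheaves on del Pezzo surfaces, we show that the characteristic cycle is irreducible. This determines their local Euler obstructions, and implies that their intersection cohomology satisfies Poincar\'e duality over $\bZ$.
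\end{abstract}

\tableofcontents

\section{Introduction}

The characteristic cycle of the constant sheaf on a complex manifold is the zero section of the cotangent bundle. On a singular variety $M$, the characteristic cycle $\CC(IC_M)$ of the intersection complex may have further components, conormal to singular strata. Their multiplicities are hard to compute, even when the stalks of $IC_M$ are known. They vanish for Schubert varieties in Grassmannians \cite{BFL} and for theta divisors of non-hyperelliptic Jacobians \cite{BB}, and they are known for determinantal varieties \cite{Raicu}. They do not vanish for Schubert varieties in general \cite{KSa}.

Many moduli spaces are good moduli spaces of smooth stacks $\cX$. Such a space $M$ is stratified by the isomorphism type of the stabilizer. Near a point $x$ it is \'etale locally of the form $N_x\git G_x$, where $N_x$ is the tangent space of $\cX$ at the closed point over $x$ and $G_x\subset GL(N_x)$ is the image of the stabilizer. The intersection cohomology of these spaces has been studied extensively since \cite{Kirwan}. Our first result describes their characteristic cycles.

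For an invariant function $f$ on a representation $V$ of a reductive group, let $P_f(y)$ be the normalized Poincar\'e series of the equivariant vanishing cohomology of $f$ along the null cone (Definition \ref{defn: admissible}). This is a Laurent series at $y=0$. The idea of the paper is to evaluate it at $y=\infty$.

\begin{thm}[Theorem \ref{thm: cc}; Corollary \ref{cor: orthogonal}]\label{thm: A}
Let $M$ be the good moduli space of a smooth connected stack $\cX$ with affine diagonal. Suppose that each $N_x$ contains a closed $G_x$-orbit with finite stabilizer. Then $\CC(IC_M)=\sum_S m_S[T^*_S]$, where $S$ runs over the strata, and for $x\in S$ the following hold.
\begin{enumerate}[(a)]
\item For a general invariant function $f$ on $N_x$ (Definition \ref{defn: general}), the series $P_f(y)$ is a rational function, and $m_S=P_f(\infty)$.
\item If $N_x$ has an invariant nondegenerate quadratic form, then $m_S=1$ when $G_x$ is a finite subgroup of $SL(N_x)$, and $m_S=0$ otherwise.
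\end{enumerate}
\end{thm}

For representations of quivers, the numbers $m_S$ answer a question that comes from physics. Building on work of Denef \cite{Denef}, Manschot, Pioline and Sen proposed a \emph{Coulomb branch formula} for the refined Donaldson--Thomas invariants $\Omega^\zeta_\gamma(y)$ of a quiver with generic potential \cite{MPS1,MPS2,MPS3}; see \cite{MPS4} for a survey. It expresses these Laurent polynomials, for all generic stability parameters $\zeta$, in terms of \emph{single-centered invariants} $\Osc_\beta$. The conjecture is that the $\Osc_\beta$ are constants, independent of both $\zeta$ and $y$. They are expected to count the ``pure Higgs'' states found in \cite{BBBEV,LWY}.

Independence of $\zeta$ is a matter of wall-crossing, and formulas of this kind in terms of attractor invariants are proved in \cite{Moz,AB}. Independence of $y$ is a geometric statement about the potential. As far as we know, it had been established only for quivers without oriented cycles, for cyclic quivers in dimension $(1,\dots,1)$, and in further examples \cite{MPS2,MPS3,LWY}.

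\begin{thm}[Proposition \ref{prop: quiver limit}; Theorem \ref{thm: coulomb}]\label{thm: B}
Let $Q$ be a finite quiver and $\gamma$ a dimension vector. Let $W$ be a general linear combination of the cycles of lengths $2,\dots,N$, where $N\geq\max(2,|\gamma|^2)$. Then the following hold.
\begin{enumerate}[(a)]
\item The Coulomb branch formula computes $\Omega^\zeta_\gamma(y)$ for every generic $\zeta$, with single-centered invariants $\Osc_\beta$ that are nonnegative integers.
\item If $Q$ has no simple representation of dimension $\beta$, then $\Osc_\beta=0$. Otherwise $\Osc_\beta$ is the multiplicity of the stratum of the zero representation in $\CC(IC_{M_\beta})$, where $M_\beta$ is the moduli space of semisimple representations of dimension $\beta$.
\end{enumerate}
\end{thm}

We define $\Omega^\zeta_\gamma(y)$ as the Poincar\'e polynomial of the BPS cohomology of nilpotent representations, in the sense of \cite{DM}. Part (a) holds more generally whenever the zero representation is isolated among the semisimple modules over the Jacobi algebra of each dimension $\beta\leq\gamma$. Our conventions for the Coulomb branch formula are stated in Section \ref{sec: quivers}.

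In Section \ref{sec: applications} we apply Theorem \ref{thm: A} to moduli of bundles and sheaves.

\begin{thm}[Theorem \ref{thm: G-bundles}; Corollary \ref{cor: consequences}]\label{thm: C}
Let $C$ be a smooth projective curve of genus $g\geq2$, and let $M$ be the moduli space of semistable vector bundles on $C$ of any given rank and degree. Then $\CC(IC_M)$ is irreducible. The local Euler obstruction of $M$ is the Euler characteristic of its local intersection cohomology, and the integral intersection complex of $M$ is Verdier self-dual.
\end{thm}

The same holds for moduli of sheaves on del Pezzo surfaces. For principal bundles with any connected reductive structure group, the components of the characteristic cycle correspond to the strata of stable bundles, and each has multiplicity one.

\subsection*{Notation}

We work over $\bC$. Stacks are of finite type, and reductive groups may be disconnected. Sheaves have complex coefficients and are taken in the classical topology, unless we say otherwise. The complex $IC_M$ is perverse, and the vanishing cycle functor $\phi_f$ is normalized to preserve perversity. The Poincar\'e series of a graded vector space $H$ is $\sum_k\dim H^k\,(-y)^k$. The degree of a rational function of $y$ is its order of growth at $y=\infty$. We call a rational function \emph{symmetric} if it is invariant under $y\mapsto y^{-1}$.

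\section{Multiplicities in the decomposition theorem}\label{sec: multiplicities}

\subsection{Preliminaries and notation}

Let $V$ be a representation of a reductive group $G$. Set $M=V\git G$ and $\delta=\dim V-\dim G$, and let
\[
\pi\colon[V/G]\to M,\qquad K=R\pi_*\bC[\delta].
\]
A point of $V$ is \emph{stable} if its orbit is closed and its stabilizer is finite. We put $\ICst_M=IC_M$ if $V$ has a stable point, and $\ICst_M=0$ otherwise.

We use the following facts. They are due to Kinjo \cite{Kinjo} for good moduli spaces in general, and to Davison--Meinhardt \cite{DM} for quivers.
\begin{enumerate}[(1)]
\item The complex $K$ is a direct sum of shifts of simple perverse sheaves, with finitely many in each degree.
\item The functor $R\pi_*$ on constructible complexes commutes with base change and with vanishing cycles.
\end{enumerate}
For a simple perverse sheaf $P$, let $\mu_P(y)=\sum_k n_k(-y)^k$, where $n_k$ is the multiplicity of $P[-k]$ in $K$.

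We also use the slice theorem \cite{Luna}. A \emph{stratum} of $M$ is a connected component of the locus where the stabilizer of the closed orbit is conjugate to a given subgroup $H$. There are finitely many strata, and they are smooth. Let $N$ be the normal space to a closed orbit over a stratum $S$, and write $N=N^H\oplus N'$ as $H$-representations. Then $\pi$ is \'etale locally isomorphic to $[N/H]\to N\git H$, and
\begin{equation}\label{eq: dimensions}
\dim S=\dim N^H,\qquad \delta=\dim N-\dim H.
\end{equation}

Let $L$ be an irreducible local system on $S$. If the cohomology sheaves of a complex $F$ are locally constant on $S$, we record the Jordan--H\"older multiplicities of $L$ in the series
\[
h_{S,L}(F)=\sum_k\,[\cH^k(F)|_S:L]\,(-y)^{k+\dim S}.
\]

\subsection{The degree of the multiplicities}

\begin{lemma}\label{lemma: stalks}
The cohomology sheaves of $K$ are locally constant on each stratum $S$, and only finitely many irreducible local systems $L$ occur in them. Each $h_{S,L}(K)$ is a rational function of degree at most $-\dim N'-\rk H$.
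\end{lemma}
\begin{proof}
Let $Y\subset V$ be the union of the closed orbits over $S$. By \cite{Luna}, we have $[Y/G]=[Y^H/N_G(H)]$, and $Y^H\to S$ is a principal bundle under $N_G(H)/H$. The fiber of $\pi$ over a point of $S$ is the quotient by $H$ of the null cone of $N$, which contracts equivariantly to the origin. By base change, restriction to $[Y/G]$ therefore identifies $(R^k\pi_*\bC)|_S$ with the local system attached to the action of the finite group $\pi_0(N_G(H)/H)$ on $H^k(BH)$. This proves the first assertion.

The ring $H^\bullet(BH)$ consists of the $\pi_0(H)$-invariants in $H^\bullet(BH^\circ)$. The latter is a polynomial ring on $\rk H$ generators. Their degrees $2k_j$ satisfy $\sum_j(2k_j-1)=\dim H$. By character theory, the multiplicity series of $L$ in $H^\bullet(BH)$ is a linear combination of graded traces of elements of $\pi_0(N_G(H))$ on this polynomial ring. Such a trace has the form $\prod_j(1-\lambda_jy^{2k_j})^{-1}$ with roots of unity $\lambda_j$, so its degree is $-\dim H-\rk H$. By \eqref{eq: dimensions}, the degree of $h_{S,L}(K)$ is at most
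\[
\dim S-\delta-\dim H-\rk H=-\dim N'-\rk H.\qedhere
\]
\end{proof}

The next proof is a triangular recursion of the kind familiar from \cite{KL}. Its entries are infinite series at $y=0$, and we estimate them at $y=\infty$.

\begin{thm}\label{thm: multiplicities}
Only finitely many simple perverse sheaves $P$ occur in $K$, and every $\mu_P$ is a rational function. If $P=\ICst_M$, then $\mu_P=1$. For all other $P$ we have $\mu_P(\infty)=0$.
\end{thm}
\begin{proof}
By Lemma \ref{lemma: stalks}, a direct summand of $K$ has locally constant cohomology sheaves on every stratum. Hence each $P$ that occurs is of the form $IC(\overline S,L)$, for a stratum $S$ and an irreducible local system $L$ on it.

Fix $(S,L)$, and let $P$ occur in $K$. If the support of $P$ does not contain $S$, then $h_{S,L}(P)=0$. If the support is $\overline S$, then $h_{S,L}(P)$ is $1$ for $P=IC(\overline S,L)$ and $0$ otherwise. If the support strictly contains $\overline S$, then $\cH^k(P)|_S=0$ for $k\geq-\dim S$, so that $h_{S,L}(P)\in y^{-1}\bZ[y^{-1}]$. Applying $h_{S,L}$ to the decomposition of $K$ gives
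\begin{equation}\label{eq: recursion}
\mu_{IC(\overline S,L)}=h_{S,L}(K)-\sum_{\operatorname{supp}P\supsetneq\overline S}\mu_P\,h_{S,L}(P).
\end{equation}

We argue by descending induction on $\dim S$. Suppose first that $H$ is finite and $N'=0$. This happens exactly when $V$ has a stable point and $S$ is the open stratum. Then $K|_S=\bC[\dim S]$, so the only summand with support $\overline S$ is $IC_M$, and its multiplicity series is $1$.

In every other case $\dim N'+\rk H\geq1$, so $h_{S,L}(K)$ is rational of negative degree. By induction, the sum in \eqref{eq: recursion} is finite, and each $\mu_P$ in it is rational of degree at most $0$. The right-hand side is thus rational of negative degree. It vanishes for all but finitely many $L$.
\end{proof}

\subsection{Vanishing cycles}

\begin{defn}\label{defn: admissible}
Let $f\in\bC[V]^G$ satisfy $f(0)=0$. We denote by $P_f(y)$ the Poincar\'e series of
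\[
\cH^\bullet(\phi_fK)_0=H^\bullet\bigl(\pi^{-1}(0),\phi_f\,\bC[\delta]\bigr).
\]
We say that $f$ is \emph{admissible} if the image of $\Crit(f)\subset V$ in $M$ misses a punctured neighborhood of $0$.
\end{defn}

\begin{coroll}\label{cor: limit}
Let $f$ be admissible. Then the stalk $(\phi_f\ICst_M)_0$ is concentrated in degree $0$, the series $P_f$ is a rational function, and
\[
P_f(\infty)=\dim(\phi_f\ICst_M)_0.
\]
\end{coroll}
\begin{proof}
The complex $\phi_fK=R\pi_*\phi_f\bC[\delta]$ is supported on the image of $\Crit(f)$. If $P$ occurs in $K$, then near $0$ the perverse sheaf $\phi_fP$ is supported at $0$. Its stalk there is consequently concentrated in degree $0$. We obtain
\[
P_f(y)=\sum_P\mu_P(y)\dim(\phi_fP)_0,
\]
and we conclude by Theorem \ref{thm: multiplicities}.
\end{proof}

\section{Characteristic cycles of good moduli spaces}

\subsection{Preliminaries on characteristic cycles}\label{subsec: cc}

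Let $F$ be a perverse sheaf on $M$ with coefficients in a field. There are unique integers $m_Z$, indexed by the irreducible closed subspaces $Z\subset M$, such that
\begin{equation}\label{eq: index}
\chi(F_x)=\sum_Z(-1)^{\dim Z}m_Z\Eu_Z(x)\qquad\text{for all }x\in M,
\end{equation}
where $\Eu_Z$ is the local Euler obstruction. We write $\CC(F)=\sum_Zm_Z[T^*_Z]$. For a local embedding of $M$ in a manifold, this is the characteristic cycle of $F$, with $T_Z^*$ the conormal variety of $Z$. We use the following standard properties; see \cite[Ch.~IX]{KS}, \cite[\S4.3]{Dimca} and \cite{GM}.
\begin{enumerate}[(1)]
\item The cycle $\CC(F)$ is additive in $F$ and effective, and its support is the singular support of $F$. In particular it is nonzero if $F\neq0$.
\item It commutes with \'etale pullback. If $A$ is an affine space, then $\CC(\bC_A[\dim A]\boxtimes F)=\sum_Zm_Z[T^*_{A\times Z}]$.
\item Let $f$ be a function on the ambient manifold with $f(x)=0$, and let $Z$ be smooth at $x$. Suppose that the graph of $df$ meets $T^*_Z$ transversally at $df_x$, and that $df_x$ lies on no other component of $\CC(F)$. Then $\dim(\phi_fF)_x=m_Z$.
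\end{enumerate}

\subsection{The multiplicity of a stratum}

Let $\cX$ be a smooth connected stack with affine diagonal and good moduli space $M$. For $x\in M$, define $N_x$ and $G_x\subset GL(N_x)$ as in the introduction. By \cite[Thms.~1.2 and 4.12]{AHR}, the pointed spaces $(M,x)$ and $(N_x\git G_x,0)$ have a common \'etale neighborhood. Write $N_x=N_x^{G_x}\oplus N'_x$, so that
\begin{equation}\label{eq: product}
N_x\git G_x=N_x^{G_x}\times(N_x'\git G_x).
\end{equation}
The \emph{strata} of $M$ are the connected components of the loci where the stabilizer of the closed point has a given isomorphism type. The stratum through $x$ corresponds to $N_x^{G_x}\times\{0\}$ in \eqref{eq: product}. For $\cX=[V/G]$ these are the strata of Section \ref{sec: multiplicities}.

\begin{lemma}\label{lemma: components}
Every component of $\CC(IC_M)$ is conormal to the closure of a stratum.
\end{lemma}
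\begin{proof}
Suppose that $m_Z\neq0$. Let $x$ be a general point of $Z$, and let $S$ be its stratum. Then $Z\subset S$ near $x$. By property (2), every component of the characteristic cycle of the intersection complex of \eqref{eq: product} is conormal to a product $N_x^{G_x}\times Z'$. Such a product lies in $N_x^{G_x}\times\{0\}$ only if $Z'=\{0\}$. Hence $Z=S$ near $x$.
\end{proof}

We return to a representation $V=V^G\oplus V'$ with quotient $M=V^G\times M'$. Let $s$ denote linear coordinates on $V^G$, and embed $M'$ in $\bA^e$ by homogeneous invariants $u=(u_1,\dots,u_e)$. Let $U\subset T_0^*\bA^e$ be the complement of the conormal varieties of the closures of the strata of $M'$ other than $\{0\}$. Each of these conormal varieties is irreducible of dimension $e$ and different from $T^*_0\bA^e$. Hence $U$ is open and dense.

\begin{defn}\label{defn: general}
An invariant function on $V$ is \emph{general} if it can be written as a polynomial $f(s,u)$ such that $f(0)=0$, $\partial_uf(0)\in U$, and $f(s,0)$ has a nondegenerate critical point at $s=0$.
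\end{defn}

\begin{lemma}\label{lemma: general}
A general invariant function $f$ is admissible, and $\dim(\phi_fIC_M)_0$ is the multiplicity of the stratum $V^G\times\{0\}$ in $\CC(IC_M)$.
\end{lemma}
\begin{proof}
Let $\Lambda\subset T^*(V^G\times\bA^e)$ be the union of the conormal varieties of the closures of all strata. By definition, $df_0$ lies only on the component conormal to $V^G\times\{0\}$, and the graph of $df$ meets this component transversally there. The second assertion follows from Lemma \ref{lemma: components} and property (3).

The point $df_0$ is isolated in the intersection of the graph with $\Lambda$. So, in a punctured neighborhood of $0$, the restriction of $f$ to each stratum has no critical point. On the other hand, $\Crit(f)\subset V$ is closed and invariant, so a point $x$ of its image is represented by a closed critical orbit. If $S$ is the stratum of $x$, then the union of the closed orbits over $S$ maps submersively onto $S$. Thus $x$ is a critical point of $f|_S$. This proves admissibility.
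\end{proof}

\begin{thm}\label{thm: cc}
Let $\cX$ be a smooth connected stack with affine diagonal and good moduli space $M$. Then $\CC(IC_M)=\sum_Sm_S[T^*_S]$, where $S$ runs over the strata. If $x\in S$ and $N_x$ has a $G_x$-stable point, then $m_S=P_f(\infty)$ for every general $G_x$-invariant function $f$ on $N_x$.
\end{thm}
\begin{proof}
The first assertion is Lemma \ref{lemma: components}. Since $m_S$ can be computed on $N_x\git G_x$, the second follows from Lemma \ref{lemma: general} and Corollary \ref{cor: limit}.
\end{proof}

\begin{coroll}[Orthogonal slices]\label{cor: orthogonal}
Suppose that $N_x$ has a $G_x$-stable point and a nondegenerate invariant quadratic form. Then $m_S=1$ if $G_x$ is a finite subgroup of $SL(N_x)$, and $m_S=0$ otherwise.
\end{coroll}
\begin{proof}
Put $V=N_x$ and $G=G_x$. The form is nondegenerate on $V'$. Since $V'$ has no linear invariants, its quadratic invariants are spanned by some of the $u_i$. We can therefore choose a general $f$ whose Hessian at $0\in V$ is nondegenerate.

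Every orbit in the null cone has $0$ in its closure, and $0$ is isolated in $\Crit(f)$. Hence $0$ is the only critical point in the null cone. The stalk of $\phi_f\bC[\dim V]$ at $0$ is a line in degree $0$, spanned by the vanishing sphere. The group $G$ acts on this line by $\det V$. It follows that $P_f$ is $(-y)^{\dim G}$ times the Poincar\'e series of $H^\bullet(BG,\det V)$.

As in Lemma \ref{lemma: stalks}, this gives $\deg P_f\leq-\rk G$, so $m_S=0$ if $G$ is infinite. If $G$ is finite, then $P_f=\dim(\det V)^G$.
\end{proof}

\section{Quivers with potential}\label{sec: quivers}

\subsection{Preliminaries on Donaldson--Thomas invariants}

Let $Q$ be a finite quiver with vertex set $I$. Loops and $2$-cycles are allowed. For $d,e\in\bN^I$, put $|d|=\sum_id_i$ and
\[
\chi(d,e)=\sum_id_ie_i-\sum_{i\to j}d_ie_j,\qquad\langle d,e\rangle=\chi(e,d)-\chi(d,e).
\]
Let $R_d$ be the space of representations of dimension $d\neq0$, with its action of $G_d=\prod_iGL_{d_i}$, and let $M_d=R_d\git G_d$. We apply Section \ref{sec: multiplicities} to the group $G_d/\mathbb G_m$. Its stable points are the simple representations.

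A \emph{potential} $W$ is a linear combination of cycles of length at least $2$. Its trace is an invariant function $W_d$ on $R_d$, whose critical points are the modules over the Jacobi algebra. Fix $\gamma\in\bN^I\setminus\{0\}$. We call $W$ \emph{admissible} if $W_d$ is admissible for all $0<d\leq\gamma$. From now on all dimension vectors are at most $\gamma$.

Let $A_d(y)$ be the Poincar\'e series of the cohomology of $\phi_{W_d}\bC[-\chi(d,d)]$ on the substack of nilpotent representations in $[R_d/G_d]$. The Leray--Hirsch theorem for the gerbe $[R_d/G_d]\to[R_d/(G_d/\mathbb G_m)]$ gives
\[
A_d=\frac{-y}{1-y^2}\,P_{W_d}=\frac{P_{W_d}}{y-y^{-1}}.
\]
For admissible $W$, we define
\[
\Osc_d=\dim\bigl(\phi_{W_d}\ICst_{M_d}\bigr)_0\in\bZ_{\geq0}.
\]

\begin{prop}\label{prop: quiver limit}
\begin{enumerate}[(a)]
\item If $W$ is admissible, then $A_d$ is a rational function, and $(y-y^{-1})A_d$ tends to $\Osc_d$ as $y\to\infty$.
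\item Let $N\geq\max(2,|\gamma|^2)$. There is a dense open set of linear combinations $W$ of the cycles of lengths $2,\dots,N$ for which $W$ is admissible and each $\Osc_d$ is the multiplicity of the stratum of $0$ in $\CC(\ICst_{M_d})$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) is Corollary \ref{cor: limit}.

For (b), the fixed part of $R_d$ consists of the scalar parts $s$ of the loops. Its complement $R_d'$ consists of the representations whose loops are traceless. By \cite[Thm.~1]{LP}, the invariants of $R_d'$ are generated by the traces $u_w$ of the cycles $w$ of lengths $2,\dots,N$. If $W=\sum_wc_ww$, then expanding each loop into its scalar and traceless parts gives
\[
W_d\equiv\sum_wc_wu_w\pmod{(s)\cdot(s,u)}.
\]
The quadratic part of $W_d(s,0)$ is a direct sum over the vertices $i$ with $d_i>0$. The summand at $i$ is $d_i$ times the quadratic form given by the coefficients of the products of two loops at $i$. So $W_d$ is general for all $(c_w)$ in a dense open set. We apply Lemma \ref{lemma: general} and intersect these sets over the finitely many $d\leq\gamma$.
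\end{proof}

A linear form $\zeta\colon\bR^I\to\bR$ is \emph{generic for} $d$ if the integral vectors in its kernel are exactly those proportional to $d$. A representation of dimension $d$ is then $\zeta$-semistable if $\zeta\leq0$ on all its subrepresentations. Let $q\colon M_d^\zeta\to M_d$ be the projective morphism from the corresponding moduli space. The \emph{Donaldson--Thomas invariant} $\Omega_d^\zeta(y)$ is the Poincar\'e polynomial of
\[
H^\bullet\bigl(q^{-1}(0),\phi_{W_d}IC_{M_d^\zeta}\bigr)
\]
if a $\zeta$-stable representation of dimension $d$ exists, and is $0$ otherwise. For admissible $W$, the self-dual complex $Rq_*\phi_{W_d}IC_{M^\zeta_d}$ is supported at $0$ in a neighborhood of $0$. Hence $\Omega_d^\zeta$ is a symmetric Laurent polynomial.

For any family $(T_d)$ of rational functions, put
\begin{equation}\label{eq: bar}
\overline T_d(y)=\sum_{m\mid d}\frac1m\,\frac{y-y^{-1}}{y^m-y^{-m}}\,T_{d/m}(y^m).
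\end{equation}
This transformation is unitriangular, hence invertible. We work in the algebra over $\bR(y)$ with basis $x^d$ and product $x^dx^e=(-y)^{\langle d,e\rangle}x^{d+e}$, where $x^d=0$ unless $d\leq\gamma$. For $\zeta$ generic for some dimension vector, define
\begin{equation}\label{eq: HN}
A^\zeta=1+\sum_{k\geq1}(-1)^{k-1}\sum A_{d_1}x^{d_1}\cdots A_{d_k}x^{d_k}.
\end{equation}
The inner sum is over the sequences of nonzero vectors with $\zeta(d_1+\dots+d_j)>0$ for $j<k$ and $\zeta(d_1+\dots+d_k)=0$. The identity we need is
\begin{equation}\label{eq: DM}
\log A^\zeta=\frac1{y-y^{-1}}\sum_{\zeta(d)=0}\overline\Omega{}^\zeta_d\,x^d.
\end{equation}
It is the combination of three known results. The cohomological wall-crossing theorem \cite[Thm.~B]{DM} gives the Harder--Narasimhan recursion for the $A_d$. Reineke's solution of that recursion \cite{Rei1} identifies $A^\zeta$ with the series of the semistable loci. The integrality theorem \cite[Thm.~A]{DM} then gives \eqref{eq: DM}. The two theorems of \cite{DM} are isomorphisms of complexes, which we push forward to $M_d$ and evaluate at $0$.

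\subsection{Coulomb indices}

Let $b=(b_{ij})$ be a real antisymmetric $n\times n$ matrix, and let $c\in\bR^n$ have sum zero. Following \cite{MPS1,MPS3}, consider the function
\[
\Phi(z)=-\sum_{i<j}b_{ij}\log(z_j-z_i)-\sum_ic_iz_i
\]
on the configurations $z_1<\dots<z_n$ modulo translation. Put $r_k=z_{k+1}-z_k$ and $\theta_k=c_1+\dots+c_k$ for $1\leq k<n$. In the coordinates $\log r_k$, the gradient $v$ of $\Phi$ is
\begin{equation}\label{eq: gradient}
v_k=\theta_kr_k-B_k(r),\qquad B_k(r)=\sum_{i\leq k<j}b_{ij}\frac{r_k}{r_i+\dots+r_{j-1}}.
\end{equation}
We assume that all $\theta_k$ are nonzero. We also assume that $b$ is \emph{generic}, meaning that no nonempty sum of distinct entries $b_{ij}$ with $i<j$ vanishes.

We show below that the zero set of $v$ is compact. Let $F(b,\theta)$ be the total index of $v$. If the critical points of $\Phi$ are nondegenerate, this is their number counted with the sign of the Hessian determinant. For $n=1$ we set $F=1$. Finally, put
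\[
E(b)=(-1)^{n-1}F\bigl(b,(-1,\dots,-1)\bigr).
\]
The behavior of $F$ across walls is studied in \cite{MPS1,MPS3}. We include a proof of the form that we need.

\begin{lemma}\label{lemma: index}
\begin{enumerate}[(a)]
\item The index $F(b,\theta)$ is well defined and locally constant in $(b,\theta)$.
\item If $n\geq2$ and $\sum_{i<j}b_{ij}>0$, then $E(b)=0$.
\item We have
\[
(-1)^{n-1}F(b,\theta)=\sum(-1)^{k-1}E(b|_{J_1})\cdots E(b|_{J_k}).
\]
The sum is over the decompositions of $\{1,\dots,n\}$ into consecutive intervals $J_1,\dots,J_k$ such that $\theta_{\max J_j}>0$ for all $j<k$.
\item Reversing the order of the labels multiplies $F$ by $(-1)^{n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The functions $B_k$ are bounded, so at a zero of $v$ we have $r_k\leq\mathrm{const}/|\theta_k|$. We claim that the $r_k$ are also bounded away from $0$, uniformly for $b$ in a compact set of generic matrices and $\theta$ in a bounded set. In this claim some $\theta_k$ may vanish.

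Otherwise there is a sequence of zeros along which $b$ converges, each $r_k$ converges in $[0,\infty]$, and some $r_k$ tends to $0$. Let $r_p,\dots,r_{q-1}$ be a maximal run of gaps tending to $0$. The coefficient of $b_{ij}$ in $B_p+\dots+B_{q-1}$ is the proportion of the segment $[z_i,z_j]$ that lies in $[z_p,z_q]$. It equals $1$ if $p\leq i<j\leq q$, and it tends to $0$ otherwise, by maximality. So $v_p+\dots+v_{q-1}$ tends to $-\sum_{p\leq i<j\leq q}b_{ij}\neq0$, a contradiction. Part (a) now follows from the homotopy invariance of the index.

(b) We have $\sum_kv_k=\sum_k\theta_kr_k-\sum_{i<j}b_{ij}$. Under the hypothesis, this is negative when all $\theta_k=-1$, so $v$ has no zeros.

(c) Fix $k$. Let $v^-$ and $v^+$ be the vector fields \eqref{eq: gradient} for the labels $\{1,\dots,k\}$ and $\{k+1,\dots,n\}$, with parameters $(\theta_j)_{j<k}$ and $(\theta_j)_{j>k}$. Let $F^\pm$ be their indices. We show that
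\begin{equation}\label{eq: jump}
F|_{\theta_k>0}-F|_{\theta_k<0}=F^-F^+.
\end{equation}
By the bounds above, for $|\theta_k|\leq1$ all zeros lie in the interior of $D\times[\epsilon,\infty)$. Here $D$ is a compact box in the variables $r_j$ with $j\neq k$. We choose $D$ large enough to contain the zeros of $(v^-,v^+)$ in its interior.

As $r_k\to\infty$, the field $(v_j)_{j\neq k}$ tends to $(v^-,v^+)$ and $B_k$ tends to $\beta=\sum_{i\leq k<j}b_{ij}\neq0$, both uniformly on $D$. Take $L$ large, and then take $|\theta_k|L<|\beta|/2$. On the face $r_k=L$, the function $v_k$ has the sign of $-\beta$. So the index on $D\times[\epsilon,L]$ does not depend on $\theta_k$ in this range.

If $\theta_k\beta<0$, there are no zeros with $r_k\geq L$. If $\theta_k\beta>0$, then $v_k$ has the sign of $\beta$ for all $r_k\geq L'$, for some $L'>L$. On $D\times[L,L']$, the field $v$ is then homotopic, without zeros on the boundary, to the product of $(v^-,v^+)$ with a function of $r_k$ that passes from $-\beta$ to $\beta$. The index there is $\operatorname{sgn}(\beta)F^-F^+$. This proves \eqref{eq: jump} for both signs of $\beta$.

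Now apply \eqref{eq: jump} to each positive $\theta_k$ in turn. This writes $F(b,\theta)$ as the sum, over the decompositions in (c), of $\prod_j(-1)^{|J_j|-1}E(b|_{J_j})$.

(d) Reversing the labels and substituting $z\mapsto-z$ replaces $\Phi$ by $-\Phi$.
\end{proof}

Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be a sequence of nonzero dimension vectors, and let $\zeta$ be generic for their sum. The data $b_{ij}=\langle\alpha_i,\alpha_j\rangle$ and $c_i=\zeta(\alpha_i)$ need not be generic, and in \cite{MPS3} they are perturbed slightly. To avoid a choice, we average over the perturbations. Let $\xi_{ij}$ (for $i<j$) and $\eta_i$ be independent standard Gaussian variables. Put $\xi_{ji}=-\xi_{ij}$ and $\eta_i'=\eta_i-\frac1n\sum_j\eta_j$. We define $F(\alpha;\zeta)$ and $E(\alpha)$ as the limits, for $\varepsilon\to0^+$, of the expected values of $F$ and $E$ at
\[
b_{ij}=\langle\alpha_i,\alpha_j\rangle+\varepsilon\xi_{ij},\qquad c_i=\zeta(\alpha_i)+\varepsilon\eta'_i.
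\]
The limits exist because $F$ and $E$ are constant on the chambers of a finite hyperplane arrangement.

\begin{defn}
Write $\langle\alpha\rangle=\sum_{i<j}\langle\alpha_i,\alpha_j\rangle$. The \emph{Coulomb index} of $\alpha$ is
\[
g(\alpha;\zeta)=\frac{(-1)^{n-1}}{(y-y^{-1})^{n-1}}\sum_{\sigma\in S_n}F(\sigma\alpha;\zeta)\,(-y)^{\langle\sigma\alpha\rangle}.
\]
\end{defn}

The Coulomb index is symmetric by Lemma \ref{lemma: index}(d). It is the average of the indices of \cite{MPS3} over all small perturbations. In particular it agrees with them whenever they do not depend on the perturbation.

\subsection{The Coulomb branch formula}\label{subsec: formula}

The formula of \cite{MPS2,MPS3} has two parts. The first is the relation
\begin{equation}\label{eq: coulomb}
\overline\Omega{}^\zeta_d=\sum_{n\geq1}\frac1{n!}\sum_{\alpha_1+\dots+\alpha_n=d}g(\alpha;\zeta)\prod_{i=1}^n\overline T_{\alpha_i},
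\end{equation}
where the rational functions $T_d$ do not depend on $\zeta$.

The second part, the \emph{minimal modification} rule, expresses the $T_d$ in terms of the single-centered invariants. Let $\mathcal R$ be the polynomial ring over $\bR(y)$ in variables $s_{\beta,m}$, for $\beta\neq0$ and $m\geq1$. The variable $s_{\beta,m}$ stands for the single-centered invariant of $\beta$ evaluated at $y^m$. Accordingly, the substitution $y\mapsto y^k$ in \eqref{eq: bar} sends $s_{\beta,m}$ to $s_{\beta,km}$.

Suppose that $T_\beta\in\mathcal R$ has been defined for $\beta<d$, with symmetric coefficients. Choose $\zeta$ generic for $d$. Then \eqref{eq: coulomb} and \eqref{eq: bar} take the form
\begin{equation}\label{eq: remainder}
\Omega_d^\zeta=T_d+\rho_d,
\end{equation}
where $\rho_d\in\mathcal R$ is determined by the earlier $T_\beta$ and has symmetric coefficients. Every symmetric rational function is uniquely the sum of a symmetric Laurent polynomial and a symmetric function vanishing at $\infty$. So there is a unique $H_d\in\mathcal R$ whose coefficients are symmetric and vanish at $\infty$, and such that the coefficients of $\rho_d+H_d$ are Laurent polynomials. The rule is
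\[
T_d=s_{d,1}+H_d.
\]
With these $T_d$, relation \eqref{eq: coulomb} defines an element $\Omega_d^{\zeta,\mathrm{Coul}}\in\mathcal R$ for every generic $\zeta$. It depends on the quiver only through the pairing $\langle-,-\rangle$.

\begin{thm}[Coulomb branch formula]\label{thm: coulomb}
Let $W$ be an admissible potential. For every $0<d\leq\gamma$ and every $\zeta$ generic for $d$, the substitution $s_{\beta,m}\mapsto\Osc_\beta$ sends $\Omega_d^{\zeta,\mathrm{Coul}}$ to $\Omega_d^\zeta(y)$.
\end{thm}

We first construct the functions $T_d$ from the geometry.

\begin{prop}\label{prop: T}
Let $W$ be admissible. There are symmetric rational functions $T_d$ with $T_d(\infty)=\Osc_d$ such that the Donaldson--Thomas invariants satisfy \eqref{eq: coulomb} for all $d$ and all $\zeta$ generic for $d$.
\end{prop}
\begin{proof}
Given rational functions $t_d$, write
\[
t^\alpha=t_{\alpha_1}x^{\alpha_1}\cdots t_{\alpha_n}x^{\alpha_n}=(-y)^{\langle\alpha\rangle}\,t_{\alpha_1}\cdots t_{\alpha_n}\,x^{\alpha_1+\dots+\alpha_n}.
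\]
Since $E(\alpha)=1$ for $n=1$, there is a unique family $(t_d)$ such that
\begin{equation}\label{eq: define t}
A_dx^d=\sum_{n\geq1}\ \sum_{\alpha_1+\dots+\alpha_n=d}E(\alpha)\,t^\alpha.
\end{equation}
Define $T_d$ by $\overline T_d=(y-y^{-1})t_d$.

\emph{The value at infinity.} We show by induction on $|d|$ that $\deg(A_d-t_d)\leq-2$. By Proposition \ref{prop: quiver limit}(a), this also gives $\deg t_d\leq-1$. Consider a term of \eqref{eq: define t} with $n\geq2$ and $E(\alpha)\neq0$. Lemma \ref{lemma: index}(b) gives $\langle\alpha\rangle\leq0$. By induction, the term has degree at most $-n\leq-2$, as required.

It follows that $\overline T_d(\infty)=\Osc_d$. The factors in \eqref{eq: bar} with $m\geq2$ vanish at $\infty$, so a second induction gives $T_d(\infty)=\Osc_d$.

\emph{The relation \eqref{eq: coulomb}.} Substitute \eqref{eq: define t} into \eqref{eq: HN}. Let $C_n$ be the sum of the resulting terms that contain exactly $n$ factors $t_{\alpha_i}$, so that $A^\zeta-1=\sum_{n\geq1}C_n$. The $C_n$ involve only monomials $x^e$ with $e$ proportional to $d$. Hence they commute.

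After multiplication by $x^d/(y-y^{-1})$, the right-hand side of \eqref{eq: coulomb} becomes
\[
\sum_{n\geq1}\ \sum_{\alpha_1+\dots+\alpha_n=d}(-1)^{n-1}F(\alpha;\zeta)\,t^\alpha.
\]
Expand $F(\alpha;\zeta)$ by Lemma \ref{lemma: index}(c). The perturbations of $b$ on disjoint intervals are independent of each other and of the $\eta_i$. So the term of a decomposition $J_1,\dots,J_k$ is $(-1)^{k-1}\prod_jE(\alpha|_{J_j})$ times the limiting probability that $\theta>0$ at all the cuts.

This probability is zero if $\zeta$ is negative on the partial sum at some cut. Otherwise, split the decomposition at the cuts where $\zeta$ vanishes. We obtain $l$ groups of intervals, with $n_1,\dots,n_l$ labels respectively. The probability is then
\[
p(n_1,\dots,n_l)=\operatorname{Prob}\bigl(\eta'_1+\dots+\eta'_{n_1+\dots+n_j}>0\text{ for all }j<l\bigr).
\]
The sum is therefore the $x^d$-term of
\[
\sum_{l\geq1}(-1)^{l-1}\sum_{n_1,\dots,n_l}p(n_1,\dots,n_l)\,C_{n_1}\cdots C_{n_l}.
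\]
Given $l$ generic real numbers with sum zero, exactly one cyclic rotation has all proper partial sums positive: the one that starts just after the smallest partial sum. The law of $\eta'$ is invariant under permutations. Hence the values of $p$ on the $l$ rotations of $(n_1,\dots,n_l)$ add up to $1$. Since the $C_n$ commute, we may replace $p$ by $1/l$. The result is $\log A^\zeta$, and \eqref{eq: coulomb} follows from \eqref{eq: DM}.

\emph{Symmetry.} The functions $\Omega^\zeta_d$ and $g(\alpha;\zeta)$ are symmetric. So is $T_d$, by \eqref{eq: remainder} and induction on $|d|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: coulomb}]
Let $T_d$ be as in Proposition \ref{prop: T}, and let $T'_d$ be the image of $s_{d,1}+H_d$ under the substitution. The substitution commutes with $y\mapsto y^k$, because the $\Osc_\beta$ are constants. It is therefore enough to show that $T'_d=T_d$ for all $d$.

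Suppose that this holds for all $\beta<d$. Then $\rho_d\in\mathcal R$ specializes to the corresponding remainder for the Donaldson--Thomas invariants, which we also denote by $\rho_d$. By construction, $T'_d+\rho_d$ is a Laurent polynomial, and so is $T_d+\rho_d=\Omega_d^\zeta$. Thus $T_d-T'_d$ is a symmetric Laurent polynomial. Both $T_d$ and $T'_d$ take the value $\Osc_d$ at $\infty$. A symmetric Laurent polynomial that vanishes at $\infty$ is zero.
\end{proof}

Theorem \ref{thm: coulomb} and Proposition \ref{prop: quiver limit}(b) prove Theorem \ref{thm: B}.

\begin{remark}
The single-centered invariant is the dimension of a vector space that is defined without any stability parameter, namely the stalk at $0$ of $\phi_{W_d}\ICst_{M_d}$. Its independence of $y$ is the statement that a perverse sheaf supported at a point lives in a single degree. The minimal modification rule corresponds to the support condition for intersection complexes, which entered in \eqref{eq: recursion}.
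\end{remark}

\section{Applications}\label{sec: applications}

\subsection{Moduli of principal bundles on a curve}

Let $C$ be a smooth projective curve of genus $g\geq2$, and let $G$ be a connected reductive group with Lie algebra $\mathfrak g$. The stack of semistable $G$-bundles of a fixed topological type is smooth and connected, and it has a projective good moduli space $M_G$. Its closed points are the polystable bundles. Such a bundle $E$ is stable exactly when $\Aut(E)/Z(G)$ is finite, and the stable bundles are dense \cite{Ram}.

\begin{thm}\label{thm: G-bundles}
We have $\CC(IC_{M_G})=\sum_S[T^*_S]$, where $S$ runs over the strata that consist of stable bundles. In particular, $\CC(IC_{M_G})$ is irreducible for $G=GL_r$ and $G=SL_r$.
\end{thm}
\begin{proof}
Let $E$ be polystable, with image $x\in M_G$. Embed $H=\Aut(E)$ in $G$ by evaluating at a point of $C$, and let $\mathfrak h$ be its Lie algebra. The bundle $\ad E$ is semistable of degree $0$, so each of its $H$-isotypic summands has degree $0$. Riemann--Roch for these summands gives an isomorphism of $H$-representations
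\[
N_x=H^1(C,\ad E)\cong\mathfrak g^{\oplus(g-1)}\oplus\mathfrak h.
\]
Both $\mathfrak g$ and $\mathfrak h$ carry nondegenerate invariant forms, so $N_x$ does too. Since $g\geq2$, we have $G_x=H/Z(G)$. The density of the stable bundles and the slice theorem show that $N_x$ has a stable point. Hence Corollary \ref{cor: orthogonal} applies.

The group $G_x$ is finite exactly when $E$ is stable. In that case $H$ acts trivially on $\mathfrak h$. It acts on $\mathfrak g$ with determinant $1$, because $G$ is connected. So $G_x\subset SL(N_x)$. This proves the formula. For $GL_r$ and $SL_r$, all stable bundles have automorphism group $Z(G)$, so they form a single stratum.
\end{proof}

\subsection{Moduli of sheaves on del Pezzo surfaces}

\begin{thm}\label{thm: del pezzo}
Let $X$ be a smooth del Pezzo surface. Let $M$ be a connected component of the moduli space of sheaves of dimension $1$ or $2$ on $X$ that are Gieseker semistable with respect to $-K_X$. If $M$ contains a stable sheaf, then $\CC(IC_M)$ is irreducible.
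\end{thm}
\begin{proof}
Let $\bigoplus_iE_i\otimes V_i$ be a polystable sheaf, with the $E_i$ stable and pairwise non-isomorphic. The sheaf $E_i\otimes K_X$ is stable, and its reduced Hilbert polynomial is smaller than that of $E_j$. By Serre duality $\Ext^2(E_i,E_j)=0$, so the stack is smooth. Its component over $M$ is thus irreducible, and the stable sheaves are dense in it.

By Riemann--Roch, $\chi(E_i,E_j)-\chi(E_j,E_i)$ equals $K_X\cdot\bigl(\rk(E_i)c_1(E_j)-\rk(E_j)c_1(E_i)\bigr)$ up to sign. This vanishes, because either the ranks are zero or the slopes are equal. Hence $\dim\Ext^1(E_i,E_j)$ is symmetric in $i$ and $j$. The trace pairing then gives a nondegenerate invariant quadratic form on
\[
N_x=\bigoplus_{i,j}\Hom(V_i,V_j)\otimes\Ext^1(E_i,E_j).
\]
The group $G_x$ is connected, so it is finite only if it is trivial. In that case the stratum of $x$ is open. We conclude by Corollary \ref{cor: orthogonal}.
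\end{proof}

\subsection{Euler obstructions and integral duality}

The use of characteristic cycles to control reduction modulo $p$ in part (b) below is due to Vilonen--Williamson \cite{VW}.

\begin{coroll}\label{cor: consequences}
Let $M$ be the moduli space of semistable vector bundles of given rank and degree on $C$, or a moduli space as in Theorem \ref{thm: del pezzo}. Then the following hold.
\begin{enumerate}[(a)]
\item For all $x\in M$, we have $\Eu_M(x)=\sum_k(-1)^k\dim\cH^{k-\dim M}(IC_M)_x$.
\item For every prime $p$, we have $IC_M(\bZ)\otimes^L\mathbb F_p\cong IC_M(\mathbb F_p)$.
\item The complex $IC_M(\bZ)$ is Verdier self-dual. In particular, the intersection pairing on $I\!H^\bullet(M,\bZ)$ modulo torsion is unimodular.
\end{enumerate}
\end{coroll}
\begin{proof}
Part (a) is \eqref{eq: index}.

For (b), the intermediate extension $IC_M(\bZ)$ is torsion-free, so its reduction modulo $p$ is perverse \cite[\S2]{Juteau}. The stalks of this reduction have the same Euler characteristics as those of $IC_M$. Its characteristic cycle is therefore $[T^*_M]$. By property (1) of Subsection \ref{subsec: cc}, the reduction is simple, so it is $IC_M(\mathbb F_p)$.

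For (c), there is a natural morphism from $IC_M(\bZ)$ to its Verdier dual that is an isomorphism on the smooth locus \cite[\S2]{Juteau}. By (b), its reduction modulo any prime is a nonzero morphism between simple perverse sheaves, hence an isomorphism. Its cone has finitely generated stalks and vanishes modulo every prime, so it is zero.
\end{proof}

\begin{remark}
At the trivial bundle of rank $r$, the local model of $M$ is the space of semisimple $r$-dimensional representations of the quiver with one vertex and $g$ loops. Its intersection cohomology is the Donaldson--Thomas invariant of that quiver \cite{MR}, whose numerical value is computed in \cite{Rei2}. Corollary \ref{cor: consequences}(a) therefore gives
\[
\Eu_M\bigl(\mathcal O_C^{\oplus r}\bigr)=\frac1{r^2}\sum_{e\mid r}\mu(r/e)\,(-1)^{(g-1)(r-e)}\binom{ge-1}{e-1},
\]
where $\mu$ is the M\"obius function. For $r=2$ this equals $\lfloor g/2\rfloor$.
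\end{remark}

\end{document}
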